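\documentclass[10pt]{article}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{problem}{Problem}

\newcommand\Rbb{\mathbb R}
\newcommand\Zbb{\mathbb Z}
\newcommand\pa{\partial}
\newcommand\ep{\varepsilon}
\newcommand\nn{\mathbf n}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\cJ{\mathcal J}
\newcommand\cT{\mathcal T}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\fe{\mathfrak e}
\newcommand\ns{\nabla_{\!*}}
\DeclareMathOperator\Imag{Im}
\DeclareMathOperator\Real{Re}

\title{Finite-time splash singularities for the two-fluid\\ Euler equations without surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
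\maketitle

\begin{abstract}
We prove that the interface between two incompressible ideal fluids in the plane can intersect itself in finite time. The densities are arbitrary positive numbers and there is no surface tension, so the result covers the Birkhoff--Rott equation. Before the splash the interface is a real analytic simple closed curve carrying positive vorticity. Up to the splash, the curve stays bounded in $C^{2,\alpha}$ and the vorticity density in $C^\alpha$, for any prescribed $\alpha<1$. The proof treats the evolution as an elliptic problem in space and time with one degenerate point, and solves it with weighted estimates and the implicit function theorem.
\end{abstract}

\section{Introduction}

We study two incompressible irrotational fluids in $\Rbb^2$ separated by a closed curve $\Gamma(t)=\{z(s,t)\}$. A fluid of density $\rho_1>0$ fills the bounded region $\Omega_1(t)$, and a fluid of density $\rho_2>0$ fills its exterior $\Omega_2(t)$. In the absence of gravity and surface tension, their velocities and pressures satisfy
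\begin{subequations}\label{euler}
\begin{align}
\rho_j(\pa_tu_j+u_j\cdot\nabla u_j)=-\nabla p_j\quad&\text{in }\Omega_j(t),\\
\nabla\cdot u_j=\nabla^\perp\cdot u_j=0\quad&\text{in }\Omega_j(t),\\
(z_t-u_j)\cdot z_s^\perp=0,\qquad p_1=p_2\quad&\text{on }\Gamma(t),
\end{align}
\end{subequations}
and $u_2\to0$ at infinity. The vorticity is carried by the interface, with density $\omega=(u_1-u_2)\cdot z_s$. When $\rho_1=\rho_2$ this is the Birkhoff--Rott equation for a vortex sheet. For all densities the problem is locally solvable for analytic data \cite{SSBF,SS}.

When one of the fluids is replaced by vacuum, the interface can touch itself in finite time. Such \emph{splash singularities} were discovered by Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{CCFGG}; see also \cite{CS2}. A second fluid must be expelled from the closing gap, and this changes the picture. Fefferman, Ionescu and Lie \cite{FIL} showed that, with or without surface tension, a two-fluid interface cannot splash while it stays bounded in $C^4$ and the velocity of one fluid on it stays bounded in $C^3$. Related obstructions appear in \cite{CS1,Bulut,Hao}.

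Whether a splash can form at lower regularity was left open in \cite[Remark 1.2(iii)]{FIL}. With surface tension there is numerical evidence for it \cite{HLS}, and a breakdown theorem in a container which does not identify the singularity \cite{Coutand}. C\'ordoba, Enciso and Grubic \cite{CEG} took the construction of a two-fluid splash as their long-range goal, and found stationary self-intersecting interfaces as a first step. Without surface tension, the singularities constructed in \cite{DR,CO} are losses of smoothness of a graph, and involve no self-intersection.

In this paper we construct two-fluid splashes without surface tension. We prescribe the final configuration approximately. A \emph{symmetric splash curve} is a smooth closed curve, invariant under $z\mapsto-z$, which bounds two lobes joined at the origin, where two arcs of nonzero curvature touch. The precise definition is in Section~\ref{S.setting}.

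\begin{theorem}\label{T.main}
Let $\rho_1,\rho_2>0$ and $0<\alpha<1$. Let $z_0$ be a symmetric splash curve and $\omega_0$ a smooth, positive, symmetric density on it. For every sufficiently large even integer $k$ there are $T,\delta>0$ and a solution of \eqref{euler} for $0<|t|\le T$, with $(z,\omega)$ continuous on $|t|\le T$, such that:
\begin{enumerate}
\item[(i)] For $t\ne0$, $\Gamma(t)$ is a real analytic simple closed curve, and the jump of the tangential velocity across it is positive and real analytic.
\item[(ii)] $\Gamma(0)$ intersects itself at the origin and nowhere else. As $t\to0$, the width of $\Omega_1(t)$ at the origin is $2\delta t^k(1+o(1))$.
\item[(iii)] Uniformly for $|t|\le T$, $z$ is bounded in $C^{2,\alpha}$ and $\omega$ in $C^\alpha$. Moreover, $\|\nabla u_1(t)\|_{L^\infty}$ is comparable to $1/|t|$.
\end{enumerate}
The pair $(z,\omega)|_{t=0}$ can be taken arbitrarily close to $(z_0,\omega_0)$ in $C^{2,\alpha}\times C^\alpha$.
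\end{theorem}

Thus the analytic data at time $-T$ produce a splash at time $0$. The curvature stays bounded, which is impossible for splashes of SQG fronts and of the Muskat interfaces studied in \cite{GS}. The theorem does not address positive surface tension. Nor does it assert stability: the Cauchy problem for \eqref{euler} is ill posed in Sobolev spaces.

The mechanism is as follows. Suppose that the half-width of the neck is $x^2+t^k$. Expelling the inner fluid takes a pressure of size $|t|^{k-2}$, up to a logarithm, over a length $|t|^{k/2}$. The outer fluid streams past the neck with nonzero speed, so it responds to this pressure through an elliptic operator of order one. The resulting deflection of the interface has size $|t|^{3k/2-2}$, which is much smaller than $t^k$ when $k>4$. Hence the inner fluid cannot stop a neck that closes flatly enough.

To make this rigorous we use the fact that \eqref{euler} is elliptic in $(s,t)$ where $\omega\ne0$. This property underlies \cite{DR,CO} and the regularity theorems of \cite{Lebeau,KL,Wu}. A classical way of solving an elliptic equation locally is to correct a formal solution by the implicit function theorem, and we follow it. There are two difficulties. First, the operator degenerates at the splash point. We show that its linearization still has a range of finite codimension in suitable weighted spaces. (Weights at the contact point are also central in the stationary problem \cite{CEG}.) Second, the neck of a smooth formal solution that touches at $t=0$ is closed to all orders in $t$. We open it at order $t^k$ by a separate perturbation argument, which introduces a mild singularity at $t=0$.

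Section~\ref{S.setting} reduces \eqref{euler} to a scalar equation. Section~\ref{S.estimates} contains the weighted estimates, and Section~\ref{S.linear} the analysis of the linearized operator. Theorem~\ref{T.main} is proved in Section~\ref{S.proof}, using formal solutions that are constructed in Section~\ref{S.formal}. An approximation lemma is proved in the Appendix.

\section{Setting of the problem}\label{S.setting}

We identify $\Rbb^2$ with $\mathbb C$ and parametrize curves clockwise by $s\in\Rbb/4\pi\Zbb$. A scalar function of $s$ is \emph{symmetric} if it is $2\pi$-periodic. A symmetric splash curve is a smooth immersion with $z_0(s+2\pi)=-z_0(s)$ which is one-to-one except that $z_0(0)=z_0(2\pi)=0$. We require that, after a rotation and a reparametrization,
\[
z_0(s)=s+ih(s)\quad(|s|\le x_0),\qquad h(0)=h'(0)=0<h''(0),
\]
and that near the origin the enclosed region be $\{-h(-x)<y<h(x)\}$. The constant $x_0$ is small and fixed.

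Choose a smooth field $\nn_0$ with $\Imag(\bar z_0'\nn_0)=1$, $\nn_0(s+2\pi)=-\nn_0(s)$ and $\nn_0=i$ for $|s|\le x_0$. Put $\Xi(s,n)=z_0(s)+\ell\,\nn_0(s)$, where $\ell$ is the small root of $\ell+\frac12\Imag(\bar\nn_0'\nn_0)\ell^2=n$. Then $\Xi$ has Jacobian one and is analytic in $n$, and $\Xi(s,n)=s+i(h(s)+n)$ for $|s|\le x_0$.

Our unknown is a symmetric function $\mu(s,t)$ with zero mean in $s$. We write
\[
w=\mu_s,\qquad Q=-\mu_t,\qquad z=\Xi(s,w),\qquad \nn=\pa_n\Xi(s,w).
\]
Fix the circulation $\kappa=\int\omega_0\,ds$. When $\Gamma(t)$ is simple, let $\psi_j$ be the harmonic function in $\Omega_j(t)$ equal to $Q$ on $\Gamma(t)$, with $\psi_2=-\frac\kappa{2\pi}\log|z|+O(1)$ at infinity. Let $u_j=(\pa_y\psi_j,-\pa_x\psi_j)$, so that $\bar u_j$ is holomorphic. Since $\Imag(\bar z_sz_t)=w_t=-Q_s$, the kinematic condition holds. Thus on the interface $u_j=z_t+v_jz_s$ with $v_j$ real, and $\omega=(v_1-v_2)|z_s|^2$. Set
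\begin{equation}\label{qB}
q_j=u_j\cdot z_s=\Real(\bar u_jz_s),\qquad
B_j=\tfrac12|u_j|^2-u_j\cdot z_t=\tfrac12\Imag(\bar u_j^2z_s\nn).
\end{equation}
Bernoulli's law gives $\pa_tq_j+\pa_sB_j=-\pa_sp_j/\rho_j$. So \eqref{euler} reduces to the following.

\begin{problem}
With $\xi=\rho_1q_1-\rho_2q_2$ and $B=\rho_1B_1-\rho_2B_2$, find $\mu$ such that
\begin{equation}\label{problem}
\pa_t\xi+\pa_sB=0 .
\end{equation}
\end{problem}

The mean $\xi_*$ of $\xi$ is a constant determined by $\kappa$.

We shall need the standard linearization of \eqref{qB} at a fixed time (compare \cite{BHL}). Let $N_j$ be the nonnegative Dirichlet--Neumann operator, so that $\langle N_jg,g\rangle$ is the Dirichlet integral of the bounded harmonic extension of $g$ to $\Omega_j$. A dot will always denote a variation, never a time derivative. A variation $(\dot w,\dot Q)$, not necessarily symmetric, produces
\begin{equation}\label{shape}
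\begin{aligned}
\dot q_j&=\pm N_j(\dot Q-v_j\dot w)+\pa_s(\beta_j\dot w),\\
\dot B_j&=\pm v_jN_j(\dot Q-v_j\dot w)+\beta_j\dot Q_s+c_j\dot w .
\end{aligned}
\end{equation}
Here the sign is $+$ for $j=1$ and $-$ for $j=2$, and
\[
\beta_j=u_j\cdot\nn,\qquad c_j=v_j\,\nn\cdot\pa_su_j-w_t\,u_j\cdot\pa_n^2\Xi .
\]
Indeed, the Eulerian variation of $\psi_j$ has boundary value $\dot Q-\Imag(\bar u_j\nn)\dot w=\dot Q-v_j\dot w$, which gives $\dot q_j$. From $2B_j=v_j^2|z_s|^2-|z_t|^2$ one gets $\dot B_j=v_j\dot q_j-u_j\cdot(v_j\dot z_s+\dot z_t)$, where $z_t=-Q_s\nn$.

\section{Estimates in a closing neck}\label{S.estimates}

Fix an even integer $k\ge20$ and put
\[
\theta=2/k,\qquad b=1-\theta,\qquad m=k+1,\qquad \tau=2\sin(t/2).
\]
It is convenient to let $t$ range over $\Rbb/2\pi\Zbb$; the equation will only be imposed near $t=0$. We write $\|\cdot\|_\sigma$ for the $H^\sigma$ norm in $s$, and $\Lambda=|\pa_s|$.

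\subsection{Function spaces}

Let $D_1$ be a smooth, compact, convex domain in the $(x,Y)$ plane, symmetric about the origin. We assume that its part with $|x|\le x_0$ is the rectangle $[-x_0,x_0]\times[-1,1]$, which we call the \emph{neck}. Parametrize $\pa D_1$ symmetrically by $s$, with $s\mapsto(s,1)$ for $|s|\le x_0$. A function $g(s)$ then has values $g_+(x)=g(x)$ and $g_-(x)=g(2\pi-x)$ on the two sides of the neck, and we put $[g]=g_+-g_-$. Our weight is
\[
r=(x^2+\tau^k)^{1/2}.
\]
For $a=(a_1,a_2)$ let $|a|=a_1+\theta a_2$. Then $|\tau|\le r^\theta$ and $|\pa_x^{a_1}\pa_t^{a_2}r|\lesssim r^{1-|a|}$. Define
\[
\|g\|_*^2=\|g\|_{1/2}^2+\|[g]/r\|_{L^2(-x_0,x_0)}^2,\qquad
\fe(\eta)=\|\eta_s\|_{1/2}^2+\|\eta_t\|_*^2 .
\]
Among symmetric functions or distributions with zero mean in $s$, let $\cE$ be the Hilbert space with norm $(\int\fe\,dt)^{1/2}$, and let
\[
\tilde\cX=\{\mu:\ \pa_t^m\mu\in\cE,\ \tau^4\mu\in L^2_tH^{9/2}\},\qquad
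\cY=\{f:\ \pa_t^mf\in\cE^*,\ \tau^4f\in L^2_tH^{3/2}\}.
\]

\begin{lemma}\label{L.embed}
If $\mu\in\tilde\cX$, then $\pa_t^lw\in L^2_tH^{\frac12+\frac{3(m-l)}{m+4}}$ for $l\le m$, and
\[
\pa_t^lw\in C_tC^\sigma\quad\text{for}\quad \sigma<\sigma_l:=\frac{3(m-l-\frac12)}{m+4},\quad l\le k .
\]
The second embedding is compact, and so is the first if its exponent is decreased.
\end{lemma}

\begin{proof}
For a function of $t$ and $0<d\le1$ one has $\|f\|_{L^2}\lesssim d^{-4}\|\tau^4f\|_{L^2}+d^m\|\pa_t^mf\|_{L^2}$. Apply this to the part of $w$ with spatial frequency about $2^n$, with $d=2^{-3n/(m+4)}$. This gives the first claim for $l=0$. The rest follows from the Gagliardo--Nirenberg inequalities in $t$ and Sobolev embedding in $s$. For compactness when $l=m$, note that $\pa_t^{m+1}w\in L^2_tH^{-1/2}$.
\end{proof}

Since $k\ge20$, we can fix $\gamma\in(0,1)$ with
\[
\sigma_2>2+\gamma,\qquad \sigma_{k/2+2}>1+\gamma,\qquad\text{and we have}\qquad \sigma_l>2-\theta l\quad(l\le k).
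\]
We shall work in the closed subspace of finite codimension
\[
\cX=\{\mu\in\tilde\cX:\ \pa_t^lw(0,0)=0\ \text{for }l<k\},
\]
and we put $\delta(\mu)=\pa_t^kw(0,0)/k!$. The function $e=\tau^k\sin s$ belongs to $\cX$ and has $\delta(e)=1$.

Let $w_e$ be the even part of $w$ in $s$. For $\mu\in\cX$ we have $|\pa_t^lw(0,t)|\lesssim|\tau|^{k-l}\le r^{2-\theta l}$. So Lemma~\ref{L.embed} gives, in the neck,
\begin{equation}\label{pointwise}
|\pa_x^{a_1}\pa_t^{a_2}w|\lesssim r^{1-|a|},\qquad |\pa_x^{a_1}\pa_t^{a_2}w_e|\lesssim r^{2-|a|},
\end{equation}
whenever $a_1=0$ and $a_2\le k$, or $a_1,a_2\le2$. The constants are controlled by norms into which $\cX$ embeds compactly.

We next define spaces of functions on $D_1\times(-T,T)$, for small $T$. Put
\[
\ns=(\pa_x,\,r^{-2}\pa_Y),\qquad d\sigma=r^2\,dx\,dY .
\]
Let $C^\gamma_*$ be the H\"older space for the metric $r^{-4}dx^2+dY^2$. Choose smooth vector fields $Z_1,Z_2$ tangent to $\pa D_1$, with no common zero on $\pa D_1$, such that $Z_1=\pa_x$ and $Z_2=0$ for $|x|\le x_0/2$. We take $Z_1$ odd and $Z_2$ even under the central symmetry. Write $\pa^a=Z^{a_1}\pa_t^{a_2}$, where $Z$ is either field. We use three groups of indices, and measure $r^{|a|}\pa^af$ in a norm that depends on the group:
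\[
\begin{array}{lll}
\text{low:}&(0,l)\text{ with }l\le \frac k2+1,\ (1,0),\ (1,1)&\text{in }L^\infty_tC^\gamma_*,\\[2pt]
\text{temporal:}&(0,l)\text{ with }\frac k2+2\le l\le m&\text{in }L^2(r^{-2-4\theta}\,d\sigma\,dt),\\[2pt]
\text{spatial:}&(2,0),\ (2,1),\ (3,0)&\text{in }L^2(\tau^8r^{-3-6\theta}\,d\sigma\,dt).
\end{array}
\]
Derivatives are taken in the sense of distributions on $\{r>0\}$. Let $\cA$ be the space where all these norms are finite. Let $\cA^-$ be the space obtained by omitting the \emph{top} indices $(0,m)$ and $(3,0)$.

Both measures above are finite. In each term of Leibniz's formula at most one factor has an index that is not low, and that index is in the same group as $a$. Hence $\cA$ and $\cA^-$ are Banach algebras, and a function bounded away from zero is invertible in them.

For the outer fluid let $D_2$ be the closed exterior of the unit disk, compactified by an inversion, and extend $Z_1,Z_2$ from the boundary. There we use the same definitions with $r\equiv1$. The proofs below are written for $D_1$. On $D_2$ they reduce to the standard estimates on a fixed smooth domain.

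\subsection{The Dirichlet problem}

We use a smoothing extension, as is customary for water waves \cite{Lannes}. Let $S_\ep$ be convolution in $x$ with an even mollifier supported in $[-\ep,\ep]$. For a function $f(s)$ set
\[
f^\sharp=\zeta(x)\Big(\frac{1+Y}2S_\ep f_++\frac{1-Y}2S_\ep f_-\Big)+(1-\zeta(x))Pf,\qquad \ep=(1-Y^2)r^2 .
\]
Here $P$ is the harmonic extension to $D_1$, and $\zeta$ is an even cutoff equal to $1$ for $|x|\le x_0/4$ and to $0$ for $|x|\ge x_0/2$. On $D_2$, let $f^\sharp$ be the harmonic extension multiplied by a cutoff.

Let $S'_\ep$ denote convolution at scale $\ep$ with any smooth kernel supported in $[-1,1]$. Since $\pa_\ep S_\ep=S'_\ep\pa_x$, in the region $\zeta=1$ the components of $\ns f^\sharp$ are sums of terms
\begin{equation}\label{terms}
c\,S'_\ep\pa_xf_\pm\qquad\text{and}\qquad c\,r^{-2}S'_\ep[f],
\end{equation}
with $c$ a polynomial in $(x,Y)$. If $\pa_x$ or $\pa_t$ falls on $c$, $r$ or $\ep$, we get terms of the same kind with an extra factor $O(r^{-1})$ or $O(r^{-\theta})$, respectively. In the neck,
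\begin{equation}\label{Sbounds}
\|S'_\ep\pa_xf\|_{L^2(d\sigma)}\lesssim\|f\|_{1/2},\qquad
\|r^pS'_\ep f\|_{L^2(d\sigma)}\lesssim\|r^{p+1}f\|_{L^2}\quad(p\in\Rbb).
\end{equation}
For the first bound, use
\[
|S'_\ep\pa_xf|^2\lesssim\ep^{-3}\int_{|y|<\ep}|f(x+y)-f(x)|^2dy,\qquad \int_{-1}^1r^2\ep^{-3}1_{\ep>|y|}\,dY\lesssim y^{-2}.
\]
The second follows from Schur's test at fixed $Y$. As $H^{1/2}\subset L^p$ for all finite $p$, we conclude that
\begin{equation}\label{ext}
\|\ns f^\sharp\|_{L^2(d\sigma)}\lesssim\|f\|_*,\qquad
\|r^p\ns f^\sharp\|_{L^2(d\sigma)}\lesssim\|f\|_{1/2}\quad(p>\tfrac12).
\end{equation}

Fix a smooth map $\Phi_0$ from $D_1$ onto the closed region enclosed by $z_0$, with boundary value $z_0$. We take it to be an orientation-preserving diffeomorphism off $\{x=0\}$, equal in the neck to $(x,h_o(x)+Yh_e(x))$, where $h_o,h_e$ are the odd and even parts of $h$. On $D_2$, let $\Phi_0$ be an immersion parametrizing the exterior, with boundary value $z_0$ and equal to the identity near infinity. Put
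\[
\Phi=\Phi_0+(z-z_0)^\sharp,\qquad M=\ns\Phi .
\]

\begin{lemma}\label{L.data}
On the set where $\sup_{|t|\le T}\|w\|_{C^2}$ is small, $\mu\mapsto M$ is analytic from $\cX$ to $\cA$. The map $\mu\mapsto\ns Q^\sharp$ is bounded from $\cX$ to $r^b\cA$. Along a weakly null sequence of variations of $\mu$, we have $\dot M\to0$ in $\cA^-$ and $\ns\dot Q^\sharp\to0$ in $r^b\cA^-$. The latter convergence also holds for the index $(3,0)$.
\end{lemma}

\begin{proof}
Consider first the region $\zeta=1$. There $\ns\Phi_0\in\cA$, and we must estimate \eqref{terms} for
\[
(z-z_0)_\pm=\pm iw(\pm x),\quad [z-z_0]=2iw_e,\qquad
\pa_xQ_\pm=\mp w_t(\pm x),\quad [Q]=-2\int_0^x\pa_tw_e .
\]
For low indices the required sup bounds follow from \eqref{pointwise} and the choice of $\gamma$. So do the H\"older bounds, because distances in $x$ are measured in units of $r^2$. For the other indices, \eqref{pointwise} gives bounded functions, which suffices, except for the terms listed next. These are estimated by \eqref{Sbounds}.

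\emph{Terms of $M$.} For temporal indices, $S'_\ep\pa_x\pa_t^lw$ must be estimated in $L^2(d\sigma\,dt)$ with the weight $r^{\theta l-1-2\theta}\lesssim1$, and $\pa_t^lw\in L^2_tH^{1/2}$. The term $r^{-2}S'_\ep\pa_t^mw_e$ requires $r^{-\theta}\pa_t^mw\in L^2$, which holds since $H^{1/2}\subset L^p$. For spatial indices, $S'_\ep\pa_x\pa^aw$ carries the weight $\tau^4r^{|a|-3/2-3\theta}\lesssim\tau^4$, and $\tau^4\pa^aw\in L^2_tH^{1/2}$. The term $r^{-2}S'_\ep\pa_x^3w_e$ only requires $\tau^4\pa_x^3w\in L^2$.

\emph{Terms of $\ns Q^\sharp$.} For the index $(0,m)$ the weight is $r^{\theta m-b-1-2\theta}=1$, so we need exactly $\int\|\pa_t^mQ\|_*^2dt<\infty$. This is part of the norm of $\cX$. For $(0,k)$ we need $r^{1-\theta}\pa_t^mw$ and $r^{-1-\theta}\pa_t^k[Q]$ to be in $L^2$. The latter follows from $|\pa_t^k[Q]|\lesssim|x|^{1-1/p}\|\pa_t^mw\|_{L^p}$ with $p$ large. For $(3,0)$ we need $\pa_x^2w_t\in L^2_tH^{1/2}$, which holds with room to spare by Lemma~\ref{L.embed}.

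Where $\zeta\ne1$ we have $r\sim1$, and we also use the usual bounds for $P$. There $z$ depends analytically on $w$ in the algebra of functions whose low derivatives lie in $L^\infty_tC^{1,\gamma}$ and whose other derivatives lie in $L^2_tH^{1/2}$, after multiplication by $\tau^4$ for spatial indices.

Apart from the two top indices of $M$ and the index $(0,m)$ of $\ns Q^\sharp$, we have only used norms into which $\cX$ embeds compactly. This gives the last assertions.
\end{proof}

Fix a small $\ep_0>0$. We call $\mu\in\cX$ \emph{admissible} if $\|w(\cdot,0)\|_{C^2}<\ep_0$ and $\delta(\mu)>0$. In that case, for $T$ small depending on $\mu$,
\begin{equation}\label{gap}
h_e+w_e\sim x^2+\delta(\mu)\tau^k\quad\text{in the neck}.
\end{equation}
Since the mollifier is even, $\det M=r^{-2}(h_e+w_e)+O(\ep_0r^2)$ where $\zeta=1$. Treating separately the cases $x^2\ge\tau^k$ and $x^2<\tau^k$, we see that $\det M$ is bounded below for small $T$. Elsewhere $\Phi$ is $C^1$-close to $\Phi_0$. So for $0<|t|\le T$ the curve $\Gamma(t)$ is simple, and $\Phi$ is a diffeomorphism onto the closure of $\Omega_j(t)$. The pulled-back stream function, still denoted by $\psi$, solves
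\begin{equation}\label{dirichlet}
\operatorname{div}_*(A\ns\psi)=0,\qquad \psi|_{\pa D_j}=Q,\qquad A=(\det M)M^{-1}M^{-\mathsf T}\in\cA .
\end{equation}
Here $-\operatorname{div}_*$ is the adjoint of $\ns$ with respect to $d\sigma$.

We call a function $\phi$ on $D_1\setminus\{x=0\}$ \emph{tempered} if $|x|^p\nabla\phi\in L^2$ for some $p$.

\begin{lemma}\label{L.dirichlet}
Let $A\in\cA$ be symmetric and uniformly positive. For $t\ne0$ let $\phi$ solve $\operatorname{div}_*(A\ns\phi-G)=0$ with $\phi|_{\pa D_1}=0$. For every $p\in\Rbb$, uniformly in $t$,
\begin{equation}\label{fixedtime}
\|r^p\ns\phi\|_{L^2(d\sigma)}\lesssim\|r^pG\|_{L^2(d\sigma)},\qquad
\|r^p\ns\phi\|_{C^\gamma_*}\lesssim\|r^pG\|_{C^\gamma_*}.
\end{equation}
The map $G\mapsto\ns\phi$ is bounded on $r^b\cA$ and on $r^b\cA^-$, and it depends analytically on $A$. At $t=0$, the homogeneous problem on $\{x\ne0\}$ has no nonzero tempered solution.
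\end{lemma}

\begin{proof}
On vertical segments we have the Poincar\'e inequality $\|r^{-2}\phi\|_{L^2(dY)}\lesssim\|\ns\phi\|_{L^2(dY)}$. Testing the equation with $e^{2\varphi(x)}\phi$ therefore gives
\[
\|e^\varphi\ns\phi\|_{L^2(d\sigma)}\lesssim\|e^\varphi G\|_{L^2(d\sigma)}\qquad\text{if }|\varphi'|\le c\,r^{-2},
\]
for a small constant $c$. The choice $\varphi=p\log\min(r,r_0)$, with $r_0$ small, proves the first estimate. Now subtract $\frac c2|\int_{x_1}^xr^{-2}|$ from $\varphi$. This bounds the mean square of $r^p\ns\phi$ on the window $|x-x_1|\le r^2$ by $\sup|r^pG|^2$. These windows have unit size in the metric defining $C^\gamma_*$, so the local Schauder estimate yields the second bound. At $t=0$, the choice $\varphi=-c/|x|$ proves the uniqueness statement.

Since $Z$ is tangent to the boundary, $\pa^a\phi$ solves the same problem with a new right-hand side. It consists of $\pa^aG$, lower derivatives of $G$, and products of derivatives of $A$ with lower derivatives of $\ns\phi$, each with the power of $r$ dictated by $|a|$. We apply \eqref{fixedtime} by induction on $a$, first to the low indices and then to the others. The product rule in $\cA$ gives all the required norms separately for $t>0$ and $t<0$.

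It remains to match the two sides. For $l\le k$, the bound on $\pa_t^{l+1}\phi$ shows that $\pa_t^l\phi$ has tempered limits as $t\to0^\pm$. Both solve the $l$ times differentiated problem at $t=0$. By induction on $l$ and uniqueness, they agree. Finally, analyticity in $A$ follows from the Neumann series.
\end{proof}

Applying this to $\psi-Q^\sharp$, we find that $\ns\psi$ and $u\circ\Phi$ belong to $r^b\cA$ and are analytic functions of $\mu$. (On $D_2$ one also subtracts the logarithm, which adds a compactly supported term to $G$.) The low indices give, on the interface,
\begin{equation}\label{ubounds}
|u_1|+|v_1|\lesssim r^b,\qquad |\pa_su_1|+|\pa_sv_1|\lesssim r^{-\theta},\qquad |\pa_tu_1|+|\pa_tv_1|\lesssim r^{b-\theta},
\end{equation}
and the same bounds with $r\equiv1$ for $u_2,v_2$. Hence $v_j$ and $\beta_j$ are continuous in $(s,t)$ and bounded in $C^b_s$. The functions $\pa_t\beta_j$ and $c_j$ are bounded.

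\subsection{Regularity properties of the nonlinear operator}

Let $\chi\in C_c^\infty(-T,T)$ satisfy $0\le\chi\le1$, with $\chi=1$ near $0$. Define
\[
F_\chi(\mu)=\pa_t\big(\chi(\xi-\xi_*)-(1-\chi)\Lambda\mu_t\big)+\pa_s\big(\chi B-(1-\chi)\Lambda\mu_s\big).
\]
Near $t=0$ this is the left-hand side of \eqref{problem}.

\begin{proposition}\label{P.analytic}
Near each admissible point, and for $T$ small, $F_\chi:\cX\to\cY$ is analytic.
\end{proposition}

\begin{proof}
The terms with $1-\chi$ are bounded by Lemma~\ref{L.embed}. For the others, consider the closed one-forms
\[
\Theta_1=\Phi^*(\bar u\,dz),\qquad\Theta_2=\Phi^*(\bar u^2dz).
\]
Their coefficients in the coframe $(dx,r^2dY)$ lie in $r^b\cA$ and $r^{2b}\cA$, respectively. By the definition of $\cA$, the following functions are in $L^2(d\sigma\,dt)$:
\begin{equation}\label{formbounds}
\pa_t^m\Theta_1,\qquad r^{-b}\pa_t^m\Theta_2,\qquad \tau^4r^{-\frac12-\theta}Z^2\pa_t\Theta_1,\qquad \tau^4r^{-\frac12-\theta}Z^3\Theta_2 .
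\end{equation}
The same is true with fewer derivatives. Here $Z$ acts by Lie derivative, so all the differentiated forms are closed.

For a closed form $\Theta$, Stokes' theorem gives
\begin{equation}\label{stokes}
\Big|\int_{\pa D_j}g\,\Theta\Big|\le\int|\Theta|\,|\ns g^\sharp|\,d\sigma .
\end{equation}
By \eqref{ext}, the boundary value of $\pa_t^m\Theta_1$ is square integrable in time with values in the dual of $\|\cdot\|_*$. The boundary values of $\pa_t^m\Theta_2$, $\tau^4Z^2\pa_t\Theta_1$ and $\tau^4Z^3\Theta_2$ lie in $L^2_tH^{-1/2}$.

By \eqref{qB}, $q_j\,ds$ is the boundary value of $\Real\Theta_1$, and $B_j\,ds$ is that of $\frac12\Imag(\nn\Theta_2)$. The factor $\nn$ is harmless. Its low derivatives are $C^1$ and so multiply $H^{-1/2}$. Its other derivatives are in $L^2_tH^{1/2}$, with the usual factor $\tau^4$, and they only meet low derivatives of $\Theta_2$, which are bounded. Thus
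\[
\pa_t^mF_\chi\in\cE^*,\qquad \tau^4Z^3F_\chi\in L^2_tH^{-3/2}\quad(Z=Z_1,Z_2),
\]
with the corresponding lower order bounds. These are the conditions defining $\cY$.

No distribution supported at $t=0$ has been lost here. To see this, test the boundary values against a smooth $g(s)$, and use in Stokes' theorem a smooth extension $\tilde g$ independent of $t$. Then $|\ns\tilde g|\lesssim r^{-2}$. For the symmetric $g$ needed for $q_j$ we can arrange $|\ns\tilde g|\lesssim r^{-1}$. By \eqref{formbounds}, the integrals $\int\Theta_p\wedge d\tilde g$ may be differentiated $m$ times in $t$ under the integral sign.
\end{proof}

Since $H^1_tH^2\subset\cE$, we have $\cY\subset H_t^{m-1}H^{-2}$. So the map
\[
Jf=\big(\pa_t^lf(\cdot,0)\big)_{0\le l\le k-1}
\]
is continuous on $\cY$. Let $\cY_0$ be its kernel.

We now describe $JF_\chi(\mu)$ in a way that does not require $\delta(\mu)>0$. Let $\mu\in\cX$ satisfy $\|w(\cdot,0)\|_{C^2}<\ep_0$. Differentiate \eqref{dirichlet} $l\le k$ times at $t=0$, on $D_2$ and on $D_1\setminus\{x=0\}$. This gives a triangular system for the Taylor coefficients of $\psi$, which we call the \emph{jet system}. By Lemma~\ref{L.dirichlet} (applied at $\mu+\lambda e$ with $\lambda$ large, which has the same $A$ at $t=0$), it has at most one tempered solution.

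A solution determines the Taylor coefficients of $\Theta_1$ and $\Theta_2$. The integrals $\int\Theta_p\wedge d\tilde g$ then determine those of $\xi$ and $B$, and of $\pa_t\xi+\pa_sB$ up to order $k-1$. We denote the last ones by $\cJ(\mu)$.

\begin{lemma}\label{L.jets}
The jet system always has a tempered solution, and $\cJ(\mu)$ is well defined. The function $\lambda\mapsto\cJ(\mu+\lambda e)$ is affine on $\Rbb$, and the velocities at $t=0$ do not depend on $\lambda$. If $\mu$ is admissible, then $\cJ(\mu)=JF_\chi(\mu)$.
\end{lemma}

\begin{proof}
For admissible $\mu$, existence and the last assertion were proved in Lemma~\ref{L.dirichlet} and Proposition~\ref{P.analytic}. Replacing $\mu$ by $\mu+\lambda e$ changes the Taylor coefficients of $Q$ and $\Phi$ only from order $k-1$ on. By uniqueness, those of $\psi$ of order at most $k-2$ do not change. A product of two changed coefficients has order at least $2k-2>k$. So the remaining equations, and the formula for $\cJ$, are affine in $\lambda$ and in the last two coefficients of $\psi$, jointly. Since $\mu+\lambda e$ is admissible for large $\lambda$, affine extrapolation gives the solution for all $\lambda$.
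\end{proof}

\section{Results on the linearized operator}\label{S.linear}

In this section $\nu$ runs through a weakly null sequence in $\cX$, and $o(1)$ denotes a quantity that tends to zero along it. Sums over $Z$ run over $Z_1,Z_2$. We put
\[
\eta=\pa_t^m\nu,\qquad W_Z=\tau^4Z^3\nu_s,\qquad \mathcal D_j=\pa_t+v_j\pa_s .
\]
By Lemma~\ref{L.embed} and interpolation, $\eta_s$ and $W_Z$ are $o(1)$ in $L^2_tH^\sigma$ for $\sigma<1/2$. In particular, $r^{-\theta}\eta_s$ and $r^{-\theta}W_Z$ are $o(1)$ in $L^2$. Define a bounded bilinear form on $\cY\times\tilde\cX$ by
\[
\cT(f,\nu)=\langle\pa_t^mf,\pa_t^m\nu\rangle+\sum_Z\langle\tau^4Z^3f,\tau^4Z^3\nu\rangle,
\]
and three functions of time by
\begin{align*}
\fa_\mu&=\sum_j\rho_j\Big(\langle N_j\mathcal D_j\eta,\mathcal D_j\eta\rangle+\sum_Z\langle N_j(v_jW_Z),v_jW_Z\rangle\Big),\\
\fa_{\rm flat}&=\langle\Lambda\eta_t,\eta_t\rangle+\langle\Lambda\eta_s,\eta_s\rangle+\sum_Z\langle\Lambda W_Z,W_Z\rangle,\qquad
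\fb=\fe(\eta)+\sum_Z\|W_Z\|_{1/2}^2 .
\end{align*}
Note that $\|\nu\|_\cX^2\lesssim\int\fb\,dt+o(1)$.

\begin{lemma}\label{L.principal}
For admissible $\mu$,
\[
\cT(DF_\chi(\mu)\nu,\nu)=\int\big(\chi\fa_\mu+(1-\chi)\fa_{\rm flat}\big)dt+o(1).
\]
\end{lemma}

\begin{proof}
Let a dot denote the derivative in the direction $\nu$. We have $\operatorname{div}_*(A\ns\dot\psi+\dot A\ns\psi)=0$. So Lemmas~\ref{L.data} and~\ref{L.dirichlet} show that $\dot M\to0$ in $\cA^-$ and $\ns\dot\psi\to0$ in $r^b\cA^-$.

Apply $\pa^a$, with $a$ a top index, to this equation and to the expressions for $\dot\Theta_p$ in terms of $\dot M$ and $\ns\dot\psi$. Every term in which the derivatives do not all fall on $\dot\Phi$ or $\dot\psi$ is $o(1)$ in the norm attached to $a$. By \eqref{fixedtime}, $\pa^a\dot\Theta_p$ therefore agrees, up to $o(1)$ in that norm, with the fixed-time variation of $\Theta_p$ caused by the variations $\pa^a\dot\Phi$ of the map and $\pa^a\dot Q$ of the boundary data. Both forms are closed, so \eqref{stokes} applies to their difference.

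The boundary value of $\pa^a\dot\Phi$ is $(\pa^a\nu_s)\nn$, up to an error that vanishes in the neck and is $o(1)$ in $L^2_tH^{1/2}$ (with the factor $\tau^4$ if $a=(3,0)$). For $a=(3,0)$, the contribution of $\pa^a\dot Q$ is $o(1)$ by Lemma~\ref{L.data}. At each time $t\ne0$ the domains are $C^{2,\gamma}$, and \eqref{shape} extends by density to variations of the map in $H^1$ and of the data in $H^{1/2}$.

We conclude the following, up to $o(1)$ in the spaces used in Proposition~\ref{P.analytic}. The functions $\pa_t^m\dot q_j$ and $\pa_t^m\dot B_j$ are given by \eqref{shape} with $(\dot w,\dot Q)=(\eta_s,-\eta_t)$. The function $\tau^4Z^3\dot B_j$ is given by \eqref{shape} with $(\dot w,\dot Q)=(W_Z,0)$. Finally, $\tau^4Z^2\pa_t\dot q_j$ is $o(1)$, since $(2,1)$ is not a top index.

Terms with a derivative on $\chi$, and commutators of $Z$ with $\pa_s$ or $\Lambda$, are of lower order and contribute $o(1)$. After integrating by parts, the terms of \eqref{shape} containing $N_j$ give $\chi\fa_\mu$. The local terms give, up to the factors $\pm\rho_j$,
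\[
\iint\chi\Big(2\beta_j\eta_s\eta_{st}-c_j\eta_s^2-c_j\sum_ZW_Z^2\Big)
=-\iint\Big(\big(\pa_t(\chi\beta_j)+\chi c_j\big)\eta_s^2+\chi c_j\sum_ZW_Z^2\Big),
\]
which is $o(1)$.
\end{proof}

\begin{lemma}\label{L.garding}
Let $\mu$ be admissible, with $\omega(\cdot,0)>0$.
\begin{enumerate}
\item[(i)] There is $c>0$ such that $\int\chi\fa_\mu\ge c\int\chi\fb-o(1)$ for all small $T$ and all $\chi$.
\item[(ii)] If $w(\cdot,0)=0$ and $\delta(\mu)\ge1$, then $\int\chi\fa_\mu\le C\int\chi\fb+o(1)$ for $T$ small depending on $\mu$. The constant $C$ depends on $\mu$ only through $\sup|v_j(\cdot,0)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use repeatedly that, for $v\in C^b$,
\begin{equation}\label{mult}
\|vg\|_{1/2}\lesssim\sup|v|\,\|g\|_{1/2}+\|v\|_{C^b}\|g\|_0 .
\end{equation}
This follows from the Gagliardo form of the norm, because $b>1/2$.

(ii) Repeat the construction of $\Phi$ and $f^\sharp$ with $r^2$ replaced by $x^2+\delta(\mu)\tau^k\ge r^2$. By \eqref{gap}, for small $T$ the new matrix $M$ and its inverse are bounded independently of $\mu$. Then \eqref{ext} gives $\langle N_jg,g\rangle\le C\|g\|_*^2$. We conclude by \eqref{mult} and the bound $|v_1|/r\lesssim r^{-\theta}$.

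(i) Let $\zeta_0$ be a cutoff supported in $(-x_0,x_0)$, and let $\zeta_1$ be a smooth function on $\pa D_1$ vanishing near $x=0$. Uniformly for small $t\neq0$,
\begin{gather}
\langle\Lambda g,g\rangle\lesssim\langle N_2g,g\rangle,\qquad
\|\zeta_1g\|_{1/2}^2\lesssim\langle N_1g,g\rangle+\|g\|_0^2,\label{trace1}\\
\|[g]/r\|_{L^2}^2+\|\zeta_0[g]\|_{1/2}^2\lesssim\langle N_1g,g\rangle .\label{trace2}
\end{gather}
The bounds \eqref{trace1} are the usual trace theorem. The first term in \eqref{trace2} is estimated by integrating across the neck. For the second, subtract from the harmonic extension of $g$ its vertical reflection in the midline of the neck. Keep the result above the midline and extend it by zero below. This gives a function on the whole region under the upper graph, with trace $[g]$ and Dirichlet integral $\lesssim\langle N_1g,g\rangle$. The trace theorem applies there uniformly.

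Say that a quantity is \emph{controlled} if the integral of $\chi$ times its square is at most $C\int\chi\fa_\mu+o(1)$, with $C$ independent of $T$ and $\chi$. Since $\eta_t$ has zero mean, \eqref{trace1} controls $\|\mathcal D_2\eta\|_{1/2}$, and hence $\|\eta_t\|_0$ and $\|\mathcal D_1\eta\|_0$. It then controls $\|\zeta_1\mathcal D_1\eta\|_{1/2}$. As $v_1-v_2$ is bounded below, subtracting controls $\|\zeta_1\eta_s\|_{1/2}$ and $\|\zeta_1\eta_t\|_{1/2}$. By \eqref{trace2}, $\|[\eta_t]/r\|_{L^2}$ is controlled too.

Near the contact point, let $U=v_2(0,0)$. It is nonzero because $v_1(0,0)=0$. Let $\vartheta=\zeta_0\eta$, where $\zeta_0$ is even and equal to $1$ near $0$, and write $\vartheta_e,\vartheta_o$ for its even and odd parts. Given $\ep>0$, take the support of $\zeta_0$ and $T$ so small that $|v_1|+|v_2-U|\le\ep$ on a neighborhood of that support. By \eqref{mult} and \eqref{trace2}, the norms
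\[
\|\vartheta_t+U\vartheta_s\|_{1/2}\qquad\text{and}\qquad\|\pa_t\vartheta_o\|_{1/2}
\]
are bounded by controlled quantities plus $C\ep\|\vartheta_s\|_{1/2}$. Integrating by parts in $s$ and $t$, and using parity, we get
\begin{align*}
\int\chi\|\vartheta_t+U\vartheta_s\|_{1/2}^2
&=\int\chi\Big(\|\vartheta_t\|_{1/2}^2+U^2\|\vartheta_s\|_{1/2}^2+4U(\pa_t\vartheta_o,\pa_s\vartheta_e)_{H^{1/2}}\Big)+o(1)\\
&\ge\int\chi\Big(\|\vartheta_t\|_{1/2}^2+\tfrac12U^2\|\vartheta_s\|_{1/2}^2-8\|\pa_t\vartheta_o\|_{1/2}^2\Big)+o(1).
\end{align*}
For small $\ep$ this controls $\|\vartheta_t\|_{1/2}$ and $\|\vartheta_s\|_{1/2}$. Since $\eta$ is symmetric, $\fe(\eta)^{1/2}$ is controlled.

Finally, \eqref{trace1} controls $\|v_2W_Z\|_{1/2}$ and $\|\zeta_1v_1W_Z\|_{1/2}$. Since $v_2\ne0$ near $x=0$ and $v_1\ne v_2$ everywhere, it controls $\|W_Z\|_{1/2}$.
\end{proof}

Our formal solution will have $\delta(\mu)=0$, so $F_\chi$ is not defined near it. Lemma~\ref{L.jets} suggests the substitute
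\[
H(\mu)=\frac{R\,F_\chi(\mu+e)-F_\chi(\mu+Re)}{R-1},\qquad R>1,
\]
which satisfies $JH(\mu)=\cJ(\mu)$.

\begin{proposition}\label{P.fredholm}
Let $\mu\in\cX$, and suppose that $\omega(\cdot,0)>0$.
\begin{enumerate}
\item[(i)] If $\mu$ is admissible and $T$ is small, then $DF_\chi(\mu):\cX\to\cY$ has closed range of finite codimension.
\item[(ii)] If $w(\cdot,0)=0$ and $\delta(\mu)=0$, then one can choose $R$ and $\chi$ so that $H$ is analytic near $\mu$ and $DH(\mu)$ has closed range of finite codimension.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L$ be the operator in question. We claim that
\begin{equation}\label{coercive}
\cT(L\nu,\nu)\ge c'\|\nu\|_\cX^2-o(1)\qquad\text{for some }c'>0.
\end{equation}
In case (i) this follows from Lemmas~\ref{L.principal} and~\ref{L.garding}, since $r$ is bounded below on the support of $1-\chi$.

In case (ii), Lemma~\ref{L.principal} holds for $L$ with $\fa_\mu$ replaced by $(R\fa_{\mu+e}-\fa_{\mu+Re})/(R-1)$. Let $c$ be the constant of Lemma~\ref{L.garding}(i) for $\mu+e$, and $C$ that of Lemma~\ref{L.garding}(ii) for $\mu+Re$. By Lemma~\ref{L.jets}, $C$ does not depend on $R$. Choosing first $R>\max(1,C/c)$ and then $T$ small, we obtain \eqref{coercive}.

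Let $\tilde\cT:\cY\to\cX^*$ be the map $f\mapsto\cT(f,\cdot)$. By \eqref{coercive}, both $\tilde\cT L$ and its adjoint have finite-dimensional kernel and closed range. So $\tilde\cT L$ is Fredholm. It now suffices to show that $\ker\tilde\cT$ is finite dimensional. Then the range of $L$ has finite codimension, and hence is closed.

As $\cX$ has finite codimension in $\tilde\cX$, we need only consider those $f$ with $\cT(f,\nu)=0$ for all $\nu\in\tilde\cX$. Functions of $t$ alone pair to zero with $f$, so
\[
(-1)^m\pa_t^{2m}f+\tau^8\mathcal Pf=0,\qquad \mathcal P=\sum_Z(Z^3)^*Z^3 .
\]
The operator $\mathcal P$ is elliptic and nonnegative on the circle, and preserves symmetry. The coefficient $g(t)$ of $f$ along an eigenfunction with eigenvalue $\lambda$ solves an ordinary differential equation. So it is smooth, and $\int(|\pa_t^mg|^2+\lambda\tau^8g^2)\,dt=0$. Hence $f$ is independent of $t$ and lies in the finite-dimensional kernel of $\mathcal P$.
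\end{proof}

\section{Proof of Theorem~\ref{T.main}}\label{S.proof}

We need two more ingredients. The first is proved in Section~\ref{S.formal} and the second in the Appendix.

\begin{proposition}\label{P.formal}
There is a smooth $\mu^0\in\cX$ with $w(\cdot,0)=0$, $\omega(\cdot,0)=\omega_0$, $\delta(\mu^0)=0$ and $\cJ(\mu^0)=0$. For every smooth $f\in\cY$ there is a smooth curve $\lambda\mapsto\mu^\lambda\in\cX$ through $\mu^0$ such that $\delta(\mu^\lambda)=0$ and $\cJ(\mu^\lambda)=\lambda Jf$.
\end{proposition}

\begin{lemma}\label{L.density}
Smooth functions are dense in $\cY$. The space $\cY_{00}$ of elements of $\cY$ that vanish near $t=0$ is dense in $\cY_0$.
\end{lemma}

\emph{Step 1: opening the neck.} Define $H$ near $\mu^0$ as in Proposition~\ref{P.fredholm}(ii), and let $\cX_0=\{\nu\in\cX:\delta(\nu)=0\}$. The space $DH(\mu^0)\cX_0+\cY_0$ is closed, because it contains a closed subspace of finite codimension. Differentiating $JH(\mu^\lambda)=\lambda Jf$ at $\lambda=0$, we see that it contains every smooth $f$. By Lemma~\ref{L.density} it is all of $\cY$.

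We also have $H(\mu^0)\in\cY_0$. Apply the surjective form of the implicit function theorem to
\[
\cX_0\times\Rbb\to\cY/\cY_0,\qquad(\nu,\lambda)\mapsto H(\mu^0+\nu+\lambda e).
\]
Taking $\lambda>0$ small, we obtain $\mu^*$, as close to $\mu^0$ as we wish, with
\[
\delta(\mu^*)>0,\qquad H(\mu^*)\in\cY_0,\qquad DH(\mu^*)\cX+\cY_0=\cY .
\]
The last property holds because surjectivity is an open condition.

By Lemma~\ref{L.jets}, $\omega(\cdot,0)$ is the same for $\mu$ and $\mu+e$. The velocities of $\mu+e$ depend continuously on $\mu$ in $r^b\cA$. Hence $\omega(\cdot,0)$ depends continuously on $\mu$ in $C^b$, and it is positive for $\mu^*$.

\emph{Step 2: from a formal solution to a true one.} The point $\mu^*$ is admissible. Choose a new cutoff $\chi$ for which Propositions~\ref{P.analytic} and~\ref{P.fredholm}(i) hold at $\mu^*$. Near $\mu^*$ we have $JF_\chi=\cJ=JH$. Therefore
\[
F_\chi(\mu^*)\in\cY_0,\qquad DF_\chi(\mu^*)\cX+\cY_0=\cY .
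\]
The range of $DF_\chi(\mu^*)$ is closed and has finite codimension. So by Lemma~\ref{L.density} it has a finite-dimensional complement $V\subset\cY_{00}$.

The map $(\mu,g)\mapsto F_\chi(\mu)-g$ from $\cX\times V$ to $\cY$ is then a submersion at $(\mu^*,0)$. It sends each neighborhood of this point onto a neighborhood of $F_\chi(\mu^*)$, and the latter meets $\cY_{00}$. Thus there are $\mu$ arbitrarily close to $\mu^*$ with $F_\chi(\mu)\in\cY_{00}$. Such a $\mu$ solves \eqref{problem} for $|t|\le T$, after decreasing $T$. It has $\delta:=\delta(\mu)>0$ and $\omega>0$.

\emph{Step 3: properties of the solution.} By \eqref{gap}, $\Gamma(t)$ is simple for $t\ne0$, and $\Gamma(0)$ touches itself only at the origin. The interface crosses the $y$-axis at $\pm iw(0,t)$, and
\[
w(0,t)=\delta t^k(1+o(1)),\qquad w_t(0,t)=k\delta t^{k-1}(1+o(1)).
\]
This proves (ii).

Take $k$ so large that $2+\alpha<\sigma_0$ and $\alpha\le b$; this is possible since $\sigma_0\to3$ and $b\to1$. Lemma~\ref{L.embed} and \eqref{ubounds} give the uniform bounds on $z$ and $\omega$ in (iii). Since $\mu$ is as close to $\mu^0$ as we wish, $(z,\omega)|_{t=0}$ is as close to $(z_0,\omega_0)$ as we wish.

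As $\bar u_1$ is holomorphic, \eqref{ubounds} and the maximum principle give $|\nabla u_1|\lesssim|t|^{-1}$. In the other direction, $u_1$ is odd and so vanishes at the origin. At the point $iw(0,t)$ we have $|u_1|\gtrsim|w_t(0,t)|$. Hence $\|\nabla u_1\|_{L^\infty}\gtrsim|w_t(0,t)|/w(0,t)\sim|t|^{-1}$.

For $t\ne0$, $z$ is $C^2$ and $\omega$ is $C^1$ in $(s,t)$, and \eqref{euler} holds classically. We now use the regularity theorem of Lebeau \cite{Lebeau} for $\rho_1=\rho_2$ and of Kamotski and Lebeau \cite{KL} for $\rho_1\ne\rho_2$; see also \cite[Section 5.2]{BL}. It implies the following: if on an open time interval the interface of a solution of \eqref{euler} is a simple closed curve with this regularity and $\omega>0$, then the solution is $C^\infty$, and at each time the curve and the velocity jump are real analytic. After decreasing $T$ once more, this proves (i). \qed

\section{The construction of formal solutions}\label{S.formal}

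Here we prove Proposition~\ref{P.formal}. We consider smooth families $z=\Xi(s,w)$ with $w$ symmetric, $w(\cdot,0)=0$ and $w(0,t)\equiv0$. For small $t$ each of these curves touches itself at the origin without crossing. A smooth symmetric density $\omega(s,t)$ generates
\[
\psi(z)=-\frac1{2\pi}\int\omega(s)\log|z-z(s)|\,ds,\qquad
\bar u(z)=\frac1{2\pi i}\int\frac{\omega(s)\,ds}{z-z(s)} .
\]
Split $\omega$ into pieces supported on short arcs. The potential of each piece is smooth in $(z,t)$ up to its arc from either side. Near the origin, each of the two touching arcs lies on one side of the other. Hence the traces of $u_1$ and $u_2$ are smooth in $(s,t)$. Moreover, $\psi$ agrees on the closure of $\Omega_1(t)$ with a smooth function of $(z,t)$. Since $u_1$ is odd, it follows that
\begin{equation}\label{stagnation}
u_1(0,t)=0 .
\end{equation}
The jump relations give
\[
\xi=\frac{\rho_1+\rho_2}2\,(\omega+\mathsf AK\omega),\qquad
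K\omega(s)=\frac1\pi\int\Imag\frac{z_s(s)}{z(s)-z(s')}\,\omega(s')\,ds',
\]
where $\mathsf A=(\rho_1-\rho_2)/(\rho_1+\rho_2)\in(-1,1)$.

The operator $K$ is not compact, because of the contact point. For two tangent disks its spectrum is computed in \cite{JL}. We need the following fact.

\begin{lemma}\label{L.NP}
For the curve $z_0$, the operator $I+\mathsf AK$ is an isomorphism of $H^n$ for every integer $n\ge2$.
\end{lemma}

\begin{proof}
The kernel of $K$ is smooth except when one point is near the origin on the upper arc $z_+(x)=x+ih(x)$ and the other is near the origin on the lower arc $z_-(x')=x'-ih(-x')$. Consider this part of $K$, and integrate by parts $n$ times. Then $\pa^nK\omega$ is, up to sign, the integral of $\pa^n\omega$ against
\[
\frac1\pi\Imag\frac{z_+'(x)^{n+1}\,z_-'(x')^{-n}}{z_+(x)-z_-(x')},
\]
plus Cauchy integrals of lower derivatives of $\omega$. These derivatives are in $H^1$, so their Cauchy integrals are H\"older continuous and give compact operators from $H^n$ to $L^2$.

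Let $d(x)=2h_e(x)\sim x^2$. Up to sign, the displayed kernel is
\[
\frac1\pi\,\frac{d(x)}{(x-x')^2+d(x)^2}+O\Big(\frac{|x|+|x'|}{|x-x'|+x^2}\Big).
\]
The error is square integrable. The first term is bounded outside the square $|x|,|x'|\le\ep$. On that square its integral in $x'$ is at most $1$. Its integral in $x$ is at most $1+O(\ep^{1/2})$, as one sees by treating $|x-x'|\le|x'|^{3/2}$ and the complement separately.

By Schur's test, $\pa^nK\omega$ is therefore a compact term plus an operator of $L^2$ norm at most $1+O(\ep^{1/2})$ applied to $\pa^n\omega$. (The two interactions between the arcs act between different pairs of orthogonal subspaces.) As $|\mathsf A|<1$, the operators $I+\lambda\mathsf AK$ with $0\le\lambda\le1$ are semi-Fredholm on $H^n$. So $I+\mathsf AK$ has index zero.

Suppose that $\xi=0$. Since $\int q_1\,ds=0$, we get $\int\omega\,ds=0$. Green's formula then gives
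\[
0=\int\xi\psi\,ds=\sum_j\rho_j\int_{\Omega_j}|\nabla\psi|^2,
\]
and so $\omega=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P.formal}]
We solve, in formal power series in $t$,
\begin{equation}\label{formal}
w_t=\Imag(u\bar z_s),\qquad \xi_t=-\pa_sB+\lambda f,
\end{equation}
with $w=0$ and $\omega=\omega_0$ at $t=0$.

Suppose that the Taylor coefficients of $w$ and $\xi$ up to order $l$ are known, smooth and symmetric, and that those of $w$ have zero mean and vanish at $s=0$. The Taylor polynomial of $w$ defines a family of touching curves as above. By Lemma~\ref{L.NP}, the relation between $\xi$ and $\omega$ determines smooth symmetric coefficients of $\omega$ up to order $l$. The first equation in \eqref{formal} now gives the next coefficient of $w$. It has zero mean because $u_1$ is divergence free, and it vanishes at $s=0$ by \eqref{stagnation}. The second equation gives the next coefficient of $\xi$.

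Higher coefficients do not affect the earlier steps: this is clear away from the contact point, and follows there by continuity. Everything depends smoothly on $\lambda$. The mean of $\xi$, and hence the circulation, is constant to all orders.

Truncate the series at order $m+2$, take the primitive of $w$ with zero mean, and multiply by a fixed cutoff in $t$. This defines $\mu^\lambda\in\cX$, with $\delta(\mu^\lambda)=0$.

By the first equation in \eqref{formal}, $\psi=Q+O(t^{m+1})$ on the interface, after subtracting a function of $t$. For $\mu^\lambda$ the map $\Phi$ is smooth on $D_j\times(-T,T)$. Near any point with $x\ne0$ it is a local diffeomorphism into the fluid domain for small $t$. So the Taylor coefficients of $\psi\circ\Phi$ are smooth and solve the jet system. They are therefore its unique tempered solution. The Taylor coefficients of $\Theta_1$ and $\Theta_2$ are smooth closed forms on all of $D_j$, and Stokes' theorem identifies their boundary values with the classical ones. The second equation in \eqref{formal} now reads $\cJ(\mu^\lambda)=\lambda Jf$.
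\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{L.density}]
Let $S_\ep$ now be convolution in $s$ at a constant scale $\ep$. We claim that $\|S_\ep g\|_*\lesssim\|g\|_*$ for symmetric $g$, uniformly in $\ep$ and $t$.

Only the odd part $g_o$ near $s=0$ needs attention. Where $r\ge4\ep$, the weight is essentially constant on intervals of length $\ep$, and the bound is clear. Where $r<4\ep$, the function $S_\ep g_o$ vanishes at $0$, so
\[
\frac{|S_\ep g_o(x)|}{r}\lesssim\frac1{\ep^2}\int_{|y|<5\ep}|g_o|\,dy\lesssim\frac1\ep\int_{|y|<5\ep}\frac{|g_o|}r\,dy .
\]
The Cauchy--Schwarz inequality proves the claim.

By dominated convergence in $t$, $S_\ep\to I$ strongly on $\cE$. By duality, $S_\ep f\to f$ weakly in $\cY$ for each $f\in\cY$. Moreover, $S_\ep f$ belongs to $H^{m-1}_tH^2$, a space which embeds continuously in $\cY$.

Smooth functions are dense in $H^{m-1}_tH^2$. If $f\in\cY_0$, the derivatives of $S_\ep f$ of order at most $m-2$ vanish at $t=0$. So $S_\ep f$ is a limit in $H^{m-1}_tH^2$ of functions vanishing near $t=0$. Since closed subspaces are weakly closed, both assertions follow.
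\end{proof}

\end{document}
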